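\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\F{\mathbb{F}}
\newcommand\Fbar{\overline{\mathbb{F}}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Ql{\overline{\mathbb{Q}}_\ell}
\newcommand\A{\mathbb{A}}
\renewcommand\P{\mathbb{P}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\E{\mathbb{E}}
\newcommand\B{\mathcal{B}}
\newcommand\cS{\mathcal{S}}
\DeclareMathOperator\NS{NS}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\IC{IC}

\begin{document}

\begin{center}
{\bf\large Elliptic surfaces over finite fields without nontrivial sections}

\medskip
\begin{minipage}{4.3in}\small
Let $q$ be prime to $6$ and larger than an absolute constant. We show that for every $h\ge2$, a positive proportion of the elliptic curves of height $h$ over $\F_q(t)$ have no nonzero point over $\Fbar_q(t)$, and give elliptic surfaces of geometric Picard number $2$. The lower bounds for $q$ and for the proportion do not depend on $h$.
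\end{minipage}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

All fields have characteristic different from $2$ and $3$. Let $\A_h$ be the affine space, of dimension $10h+2$, of pairs $f=(A,B)$ of binary forms of degrees $4h$ and $6h$. Let $U_h\subset\A_h$ be the open set where $\Delta_f=4A^3+27B^2$ is squarefree. For $f\in U_h$ the equation $y^2=x^3+Ax+B$ defines a smooth elliptic surface $X_f\to\P^1$ with irreducible fibers. Its generic fiber $E_f$ is an elliptic curve of height $h$. A bar denotes base change to an algebraic closure. The following analogue of the Noether--Lefschetz theorem is due to Cox [Co] for $h\geq3$. For $h=2$ it follows from the theory of K3 surfaces.

\begin{theorem}\label{cox}
For $h\ge2$ and very general $f\in U_h(\mathbb{C})$, the surface $X_f$ has Picard number $2$ and $E_f(\mathbb{C}(t))=0$.
\end{theorem}

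Specialization theorems give such surfaces over number fields and global function fields, see [An] and [Am]. Over $\F_q$, Deligne's equidistribution theorem gives them when $q$ is large in terms of $h$. The statistics for $q\to\infty$ with $h$ fixed are studied in [Ka2], [La], and [FLR].

For fixed $q$ and growing $h$, one expects half of all elliptic curves to have rank $0$. Over $\Q$ a positive proportion is known to have rank $0$, see [BS]. Over $\F_q(t)$ the average rank has been bounded both analytically, see [Br] and [Ba], and through Selmer groups, see [dJ] and [BSW]. These results concern the rank over $\F_q(t)$ itself. An analogue of Theorem \ref{cox} requires rank $0$ over all the fields $\F_{q^n}(t)$ at once. As far as we know, it was open whether this happens for a positive proportion of curves over any fixed finite field. We prove that it does.

\begin{theorem}\label{main}
There are absolute constants $q_0$ and $c>0$ with the following property. For every prime power $q\ge q_0$ prime to $6$ and every $h\ge2$, there are at least $c\,q^{10h+2}$ elements $f\in U_h(\F_q)$ such that $\NS(\overline X_f)$ is generated by the zero section and a fiber, and
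$$E_f(\Fbar_q(t))=0.$$
For these $f$ and all $n\geq 1$, the analytic rank of $E_f$ over $\F_{q^n}(t)$ is $0$.
\end{theorem}

An elliptic curve of height $h$ is represented by between $(q-1)/6$ and $(q-1)/2$ elements of $\A_h(\F_q)$. With the results of Tate and Milne described in [Ul], we obtain the following.

\begin{corollary}
For $q$ and $h$ as above, a proportion at least $c/3$ of the elliptic curves of height $h$ over $\F_q(t)$ have trivial Mordell--Weil group and finite Tate--Shafarevich group, and satisfy the conjecture of Birch and Swinnerton-Dyer, over every $\F_{q^n}(t)$.
\end{corollary}

\begin{remark}
For $h=1$ the surfaces are rational and have geometric Picard number $10$. For large $h$ the conclusion should hold for about half of $U_h(\F_q)$, whatever $q$ is. We do not prove this, and we have not computed $q_0$ or $c$.
\end{remark}

Section \ref{idea} explains the method and states an equidistribution result that is uniform in $h$. The estimates needed for it are proved in sections \ref{large} and \ref{small}. Section \ref{random} constructs the functions to which it is applied, and section \ref{final} completes the proof.

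\section{The idea}\label{idea}

Set $b=12h-4$. Fix a prime $\ell\nmid q$ and an isomorphism $\Ql\cong\mathbb{C}$. The orthogonal complement of the zero section and the fiber in $H^2(\overline X_f,\Ql(1))$ defines an orthogonal lisse sheaf $V$ on $U_h$, of rank $b$ and weight $0$. For $h\ge2$ its geometric monodromy group is Zariski dense in $O(b)$, see [La], Thm.~4.4, which builds on [dJF]. For a representation $F$ of $O(b)$ we write $F(V)$ for the associated sheaf.

For $f\in U_h(\F_q)$, Frobenius gives a conjugacy class $\Theta_f$ in the compact group $O(b)$. If the fiber above $t\in\P^1(\F_{q^j})$ has $q^j+1-a_t$ points over $\F_{q^j}$, then
\begin{equation}\label{trace}
\tr\Theta_f^j=-q^{-j}\sum_{t\in\P^1(\F_{q^j})}a_t .
\end{equation}
For $\Theta\in O(b)$ we put $L(z)=\det(1-z\Theta)$. For $\Theta=\Theta_f$ we have $L\in\Q[z]$, and $L(q^{1-s})$ is the $L$-function of $E_f$.

\begin{lemma}\label{picard}
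If no eigenvalue of $\Theta_f$ is a root of unity, then $f$ has the properties listed in Theorem \ref{main}.
\end{lemma}
\begin{proof}
The rank of $\NS(\overline X_f)$ is at most the number of Frobenius eigenvalues on $H^2(\overline X_f,\Ql(1))$ that are roots of unity, see for instance [VL], Prop.~2.6. So this rank is $2$. The zero section and a fiber span a unimodular sublattice, which must be all of $\NS(\overline X_f)$. The quotient by this sublattice is $E_f(\Fbar_q(t))$, see [SS]. The analytic rank over $\F_{q^n}(t)$ is the multiplicity of $1$ as an eigenvalue of $\Theta_f^n$.
\end{proof}

Since $L$ has rational coefficients, it vanishes at all primitive $n$-th roots of unity as soon as it vanishes at one. We will average mollified values of $L$ over these roots, and show that the chance of vanishing decays fast enough to be summed over $n$. Averaging over Galois conjugates to prove nonvanishing goes back to Rohrlich [Ro]. The averages are computed for random matrices and then transferred to our family by the next proposition.

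Every irreducible character of $O(b)$ is $\chi_\lambda$ or $\det\cdot\chi_\lambda$ for a partition $\lambda$ with at most $b/2$ parts. We call $|\lambda|$ its \emph{size}. Let $V$ also denote the standard representation. An irreducible representation is \emph{$k$-admissible} if it occurs in some
\begin{equation}\label{adm}
({\textstyle\bigwedge}V)^{\otimes k}\otimes\Sym^{\le a_1}V\otimes\dots\otimes\Sym^{\le a_k}V
\qquad\text{with}\qquad\prod_{i=1}^k\binom{b+a_i}{a_i}\le2^{h/128}.
\end{equation}
Here $\bigwedge V$ is the full exterior algebra. The inequality implies $\sum a_i\le h/128$. By Pieri's rule, the Schur functors $S_\nu V$ in (\ref{adm}) have $\nu_{k+1}\le k$. The $O(b)$-constituents of $S_\nu V$ have $\lambda\subset\nu$, so we also have $\lambda_{k+1}\le k$.

A class function is $k$-admissible if it is a linear combination of $k$-admissible characters. We write $\E\,\Phi$ for the average of $\Phi(\Theta_f)$ over $f\in U_h(\F_q)$. Haar measures have mass $1$.

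\begin{proposition}\label{equi}
Let $k\ge1$ and $\epsilon>0$. If $q$ and $h$ are large enough in terms of $k$ and $\epsilon$, then every $k$-admissible class function $\Phi$ satisfies
$$\Big|\E\,\Phi-\int_{O(b)}\Phi\,\Big|\le\epsilon\,\|\Phi\|_{L^2(O(b))}.$$
\end{proposition}

For characters of large size we combine the vanishing of cohomology in a linear range with exponential bounds for Betti numbers. This strategy is used for other families in [Sa], [BDPW], and [MPPR]. The last two papers rely on homological stability, whereas we use a degeneration and a comparison of dimensions.

We collect four lemmas for later use. The letter $C$ denotes absolute constants, and $C_k$ denotes constants depending only on $k$. Cohomology groups are geometric.

\begin{lemma}\label{bad}
Let $h\geq 2$, and let $\B\subset\A_h$ be the closed set where $\Delta_f=0$ or the multiple roots of $\Delta_f$ have total multiplicity at least $h$.
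\begin{itemize}
\item[{\rm(a)}] The codimension of $\B$ is at least $h/4$, and $\#\B(\F_q)\le C^hq^{10h+2-h/4}$.
\item[{\rm(b)}] For $e\le h$, the locus where $\Delta_f$ has $e$ distinct multiple roots has codimension at least $e$.
\end{itemize}
\end{lemma}
\begin{proof}
The condition $t^2\mid\Delta_f$ has codimension $2$. If $t^m\mid\Delta_f$, then $A \bmod t^m$ determines $B \bmod t^{\lceil m/2\rceil}$ up to sign. So a root of multiplicity at least $m\ge2$ at an unspecified point imposes at least $\max(2,m/2)-1\ge m/4$ conditions. The jets of $f$ along a divisor of degree at most $4h+1$ are independent. This gives (b).

We have $f\in\B$ if and only if $\Delta_f=g_1g_2^2g_3^3$ for forms $g_i$ with $\deg g_2^2g_3^3\in\{h,h+1\}$. This gives the codimension in (a). These equations have degree at most $6$ in $O(h)$ unknowns. By B\'ezout's inequality the degrees of the components of $\B$ add up to at most $C^h$, which bounds the number of points.
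\end{proof}

For a perverse sheaf $M$ on $\P^r$ we set
$$c(M)=\sum_{j=0}^rc_j(M),\qquad c_j(M)=(-1)^{r-j}\chi\big(\Lambda_j\setminus(H\cup H'),M\big),$$
where $\Lambda_j$ is a generic $j$-plane and $H,H'$ are generic hyperplanes. The next two lemmas use the methods of [Ka1] and [WZ].

\begin{lemma}\label{cplx}
The function $c$ is additive and nonnegative, and $\sum_i\dim H^i(\P^r,M)\le3^rc(M)$. If $\Psi$ is the nearby cycle functor over a henselian discrete valuation ring, then $c(\Psi M)=c(M)$.
\end{lemma}
\begin{proof}
The complex $M|_{\Lambda_j}[j-r]$ is perverse. Its cohomology on $\Lambda_j\setminus H'$ relative to $H$ is concentrated in degree $0$, see [Be], Lemma 3.3, and so has dimension $c_j(M)$. Let $\beta_j$ be the total Betti number of $M|_{\Lambda_j}$. The excision and Gysin sequences give $\beta_j\le c_j(M)+2\beta_{j-1}+\beta_{j-2}$, and the bound follows.

For the last claim, localize the space of triples $(\Lambda_j,H,H')$ at the generic point of its special fiber. Then use that $\Psi$ commutes with smooth pullback and proper pushforward.
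\end{proof}

\begin{lemma}\label{betti}
Let $F$ be a representation of $O(b)$, and work in characteristic $p\ge5$.
\begin{itemize}
\item[{\rm(a)}] For any affine subspace $T\subset\A_h$ we have $\sum_i\dim H^i_c(T\cap U_h,F(V))\le C^h\dim F$.
\item[{\rm(b)}] Let $r<h$. Let the coefficients of $A$ and $B$ be generic forms of degrees $4$ and $6$ on $T=\P^r$. Let $j$ be the inclusion of the open set where $(A,B)\in U_h$. Then $c(j_!F(V)[r])\le C^{r+1}\binom{Ch+r}{r}\dim F$.
\end{itemize}
\end{lemma}
\begin{proof}
In case (a), put $r=\dim T$ and embed $T$ in $\P^r$. By Lemma \ref{cplx}, in both cases it suffices to bound $c(M)$ for the extension by zero $M$ of $F(V)[r]$.

Lift the data to the Witt vectors of an algebraically closed ground field. The open immersion is affine, so by theorems of Gabber the vanishing cycles of $M$ are perverse, see [Il1], \S4, and [Il2], \S2. Hence the special fiber of $M$ is a perverse subsheaf of $\Psi M$. By Lemma \ref{cplx} we may therefore work over $\mathbb{C}$. There Euler characteristics of local systems are proportional to the rank, so we may take $F$ trivial.

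By inclusion and exclusion, it remains to bound the Euler characteristic of the squarefree locus in an affine space $\A^e\subset T$. For $g\in\A^e$, let $\omega(g)$ be the Euler characteristic of the common zero set in $\P^1$ of the two partial derivatives of $\Delta$. The squarefree locus is given by $\omega=0$. The integral $\int\omega^m\,d\chi$ is the Euler characteristic of a subvariety of $\A^e\times(\P^1)^m$ defined by $2m$ equations. Each equation has degree at most $12$ in $g$, and involves only one factor $\P^1$, with degree at most $12h$.

Decompose each $\P^1$ as $\A^1\sqcup\{\infty\}$ and decompose $\A^e$ into tori. On a torus of dimension $e'$, pull back by the $h$-th power map. This multiplies the Euler characteristic by $h^{e'}$ and leaves equations of degree at most $24h$. An affine variety defined by $s$ equations of degree at most $d$ in $n$ variables has $|\chi|\le2^{n+2s}(d+1)^n$, by [AS], Thm.~5.27, see also [Ka1]. We find $|\int\omega^m\,d\chi|\le C^e(Ch)^m$, and therefore $|\int\binom\omega m d\chi|\le C^e\binom{Ch+m-1}m$. If $\omega\le\omega_0$ everywhere, then
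$$|\chi(\{\omega=0\})|=\Big|\sum_{m=0}^{\omega_0}(-1)^m\int\binom\omega m d\chi\Big|\le C^e\binom{Ch+\omega_0}{\omega_0}.$$
We can take $\omega_0=6h$ in case (a), and $\omega_0=r$ in case (b) by Lemma \ref{bad}(b).
\end{proof}

\begin{lemma}\label{lefschetz}
Let $P$ be a weighted projective space of dimension $N$ over $\F_q$, let $j\colon U\to P$ be a smooth affine open subset, and let $\mathcal F$ be a pure lisse sheaf on $U$. Let $\Lambda$ be an integral projective variety of dimension $r$ over an algebraically closed extension of $\F_q$. Let $\iota$ be a finite morphism from $\Lambda$ to the base change of $P$, with image in the smooth locus.
\begin{itemize}
\item[{\rm(a)}] For every geometric simple constituent $\cS$ of $j_!\mathcal F[N]$, the map $H^i(P,\cS)\to H^i(\Lambda,\iota^*\cS)$ is injective for $i\le r-N$.
\item[{\rm(b)}] If all these maps are zero, then $H^i_c(U,\mathcal F)=0$ for $i\ge2N-r$.
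\end{itemize}
\end{lemma}
\begin{proof}
The fundamental class of $\Lambda$ gives a morphism $\iota_*\iota^*\cS\to\cS[2N-2r]$. Its composition with restriction is the cup product with $\iota_*[\Lambda]$. This class is a nonzero multiple of the $(N-r)$-th power of an ample class. The hard Lefschetz theorem holds for $\cS$, see [BBD], 5.3.8 and 5.4.10, and gives (a). Under the hypothesis of (b) it gives $H^i(P,\cS)=0$ for $|i|\ge N-r$, which implies the claim.
\end{proof}

\section{Representations of large size}\label{large}

\begin{proposition}\label{proplarge}
For every $k$ there is a $\delta>0$ such that the following holds for $h$ large in terms of $k$. If $\chi$ is an irreducible $k$-admissible character of size greater than $h/32$, then
$$\Big|\sum_{f\in U_h(\F_q)}\chi(\Theta_f)\Big|\le C_k^h\,q^{10h+2-\delta h/2}.$$
\end{proposition}

Let $F$ be the representation with character $\chi$, occurring in (\ref{adm}). Let $r\le h/2$ be an integer to be chosen later, and put $s=12r$ and
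$$F'=({\textstyle\bigwedge}^{\le s}V)^{\otimes k}\otimes\Sym^{\le a_1}V\otimes\dots\otimes\Sym^{\le a_k}V.$$

\begin{lemma}\label{branch}
Let $V=V_0\perp V_1$ with $\dim V_1=s$. If $S\otimes G$ is an irreducible constituent of $F$ under $O(V_0)\times O(V_1)$, then $1\otimes G$ occurs in $F'$ and $\dim S\ge2^{3h/128-ks-1}$.
\end{lemma}
\begin{proof}
The representation $G$ occurs in the tensor product (\ref{adm}) formed from $V_1$, and this is contained in $F'$.

Let $\lambda$ be the partition of $F$. It is a weight of (\ref{adm}), so $\lambda_1+\dots+\lambda_s\le ks+h/128$. Let $\nu$ be a highest weight of $S$ under $SO(V_0)$. The branching rule gives $|\nu_i|\ge\lambda_{i+s}$, so $\sum|\nu_i|\ge3h/128-ks$. If a weight has a zero coordinate and a coordinate of absolute value at least $2$, we can move one unit from the second to the first along a root string. Hence $S$ has a weight with at least $3h/128-ks$ nonzero coordinates. Its images under even sign changes give the bound.
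\end{proof}

We now set up the degeneration. View $\P^r$ as the space of binary forms $g$ of degree $r$. Let $f_0=(A_0,B_0)$ be the generic point of $\A_{h-r}$. Let $w_4(g)$ and $w_6(g)$ be generic forms of degrees $4$ and $6$ in the coefficients of $g$, with values in the binary forms of degrees $4h$ and $6h$. Let $K$ be the field generated over $\Fbar_q$ by the coefficients of $f_0$, $w_4$, and $w_6$. Let $R$ be the henselization of $K[\tau]$ at $\tau=0$, with generic point $\eta$. Consider the Weierstrass family over $\P^r_R$ given by
\begin{equation}\label{family}
f=\big(g^4A_0+\tau w_4(g),\ g^6B_0+\tau w_6(g)\big).
\end{equation}
Its generic fiber is as in Lemma \ref{betti}(b). Let $j\colon T\to\P^r_\eta$ be the open set where $f\in U_h$. Let $V_0$ be the representation of $\Gamma_K=\mathrm{Gal}(K^{\rm sep}/K)$ attached to $X_{f_0}$. It has dimension $b-s$, and the image of $\Gamma_K$ is Zariski dense in $O(V_0)$. For any point $y$ of the scheme $\P^r_K$, let $T_y$ be the preimage of $T$ in the henselization of $\P^r_R$ at $y$.

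\begin{lemma}\label{local}
There is an orthogonal lisse sheaf $V_1$ on $T_y$ such that, for every representation $F''$ of $O(b)$, the sheaves $F''(V)$ and $F''(V_0\perp V_1)$ on $T_y$ have the same semisimplification.
\end{lemma}
\begin{proof}
Let $X_y$ be the fiber of (\ref{family}) at $y$, and let $X^\circ\subset X_y$ be the open set where $g\ne0$. Then $X^\circ$ is the complement of finitely many fibers in $X_{f_0}\times K(y)$. The classes in $V_0$ restrict to zero on all fibers. So the preimage $D$ of $V_0$ in $H^2_c(\overline{X^\circ},\Ql(1))$ maps onto $V_0$.

Extension by zero to $X_y$, followed by specialization, preserves cup products and the pairings with the zero section and the fiber. It therefore gives a morphism $D\to V$ of sheaves on $T_y$ whose image, modulo its radical $I$, is $V_0$. Thus $V_0$ is an orthogonal summand of $I^\perp/I$. Define $V_1$ by letting $V_0\perp V_1$ be the graded sheaf of the filtration $I\subset I^\perp\subset V$. This replaces a homomorphism into a parabolic subgroup of $O(b)$ by its projection to a Levi factor, which does not change semisimplifications.
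\end{proof}

\begin{proof}[Proof of Proposition \ref{proplarge}]
A constant quadratic twist replaces $\Theta_f$ by $-\Theta_f$. So the sum vanishes unless $-1$ acts trivially on $F$, which we now assume. Let $P$ be the quotient of $\A_h\setminus\{0\}$ by $\Gm$, acting with weight $2$ on $A$ and $3$ on $B$. It has dimension $N=10h+1$, and $F(V)$ descends to the affine open subset $U_h/\Gm$.

For a representation $F''$, set $M(F'')=\Psi(j_!F''(V)[r])$. The surjection $\mathrm{Gal}(\overline\eta/\eta)\to\Gamma_K$ splits, because its tame quotient splits and $\Gamma_K$ has $p$-cohomological dimension at most $1$ in characteristic $p$. We fix a splitting and regard $M(F'')$ as a perverse sheaf on $\P^r_K$.

By Lemmas \ref{cplx} and \ref{betti}(b), each constituent of $M(F')$ has total Betti number at most
$$C^{r+1}\binom{Ch+r}r\big(\dim{\textstyle\bigwedge}^{\le s}V\big)^k\,2^{h/128}.$$
Take $r=\lfloor\delta h\rfloor$. For $\delta$ small and $h$ large in terms of $k$, this is less than $2^{h/64}$, while every $S$ in Lemma \ref{branch} has dimension greater than $2^{h/64}$.

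We claim that for every simple constituent $M_1$ of $M(F)$, the $\Gamma_K$-module $H^*(\P^r,M_1)$ has no trivial subquotient. Write $M_1=\IC(y,\rho)$, where $y$ is the generic point of the support and $\rho$ is an irreducible representation of $\Gamma_{K(y)}$. The restriction of $\Psi j_![r]$ to the henselization at $y$ is defined and exact on all lisse sheaves on $T_y$, since modulo any power of $\ell$ these descend to an \'etale neighborhood. It commutes with tensoring by representations of $\Gamma_K$.

By Lemma \ref{local}, the semisimplification of $F(V)$ on $T_y$ is that of a sum of sheaves $S(V_0)\otimes G(V_1)$. By Lemma \ref{branch}, the constituents of each $G(V_1)$ occur in $F'(V)$. Compare the perverse constituents supported at the closed point $y$ of the henselization. We find an $S$ and a constituent $M_2=\IC(y,\rho')$ of $M(F')$ such that $\rho$ occurs in $S(V_0)\otimes\rho'$. This tensor product is semisimple by Chevalley's theorem. So $M_1$ is a direct summand of $S(V_0)\otimes M_2$, and
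$$H^*(\P^r,M_1)\subset S(V_0)\otimes H^*(\P^r,M_2).$$
A trivial subquotient would force the irreducible representation $S(V_0)^\vee$ to occur in $H^*(\P^r,M_2)$, whose dimension is too small. This proves the claim.

The generic fiber of (\ref{family}) defines a finite morphism $\iota\colon\P^r_\eta\to P_\eta$. It avoids the loci $A=0$ and $B=0$, outside which $P$ is smooth. As $\iota$ is generic and the evaluation map of the family of such morphisms is smooth, the functor $\iota^*[r-N]$ is exact on perverse sheaves defined over $\Fbar_q$. Let $\cS$ be a constituent of the extension by zero of $F(V)[N]$ to $P$. Then $\Psi(\iota^*\cS[r-N])$ is a subquotient of $M(F)$. By the claim, $H^*(\P^r_{\overline\eta},\iota^*\cS)$ has no nonzero Galois invariants. The image of $H^*(P,\cS)$ is invariant, so it is zero.

Lemma \ref{lefschetz} now gives $H^i_c(U_h/\Gm,F(V))=0$ for $i\ge2N-r$. Hence $H^i_c(U_h,F(V))=0$ for $i\ge2(N+1)-r$. We conclude with the trace formula, Deligne's bound on weights [De], Lemma \ref{betti}(a), and the inequality $\dim F\le2^{kb+h}$.
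\end{proof}

\section{Representations of small size}\label{small}

\begin{proposition}\label{propsmall}
Let $h\ge64$ and let $q$ be large in terms of $k$. Then $\#U_h(\F_q)\ge\frac12q^{10h+2}$. For every partition $\lambda$ of size $m\le h/32$ with $\lambda_{k+1}\le k$ we have
$$|\E\,\chi_\lambda|\le C_k(2q^{-1/7})^m+C^hq^{-h/8}\qquad\text{and}\qquad|\E(\det\cdot\chi_\lambda)|\le C^hq^{-h/128}.$$
\end{proposition}

The second estimate rests on the equidistribution of root numbers in residue classes. Related cancellation for the M\"obius function is proved in [SaS] when $q$ is large in terms of the characteristic. The next lemma needs no such condition.

\begin{lemma}\label{sign}
Let $h\geq 64$, let $G_0$ be a nonzero binary form over $\F_q$ of degree $m\le h/32$, and let $f_0\in\A_h(\F_q)$. Put $e=\lfloor h/16\rfloor$ and $N=10h+2-2m$. The sum of $\det\Theta_f$ over all $f\in U_h(\F_q)$ with $f\equiv f_0\bmod G_0$ has absolute value at most $C^hq^{N-e/2}$.
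\end{lemma}
\begin{proof}
Write $f_0=(A_0,B_0)$. Let $\A'$ be the space of triples $(u,A_1,B_1)$, mapping to $\A_h$ by
$$f=(u^2A_0+G_0A_1,\ u^3B_0+G_0B_1).$$
Let $P$ be the associated weighted projective space with weights $1,2,3$. It has dimension $N$, and the chart $u=1$ is our residue class. Let $j\colon U\to P$ be the part of this chart where $f\in U_h$. By Lemma \ref{bad}(a), the preimage $\B'\subset\A'$ of $\B$ has codimension at least $h/4-2m\ge3e$. Outside $\B'$ the action of $\Gm$ is free.

Fix distinct points $t_1,\dots,t_e\in\P^1(\Fbar_q)$ that are not roots of $G_0$. The $2$-jets of $f$ at these points are independent coordinates on $\A'$. The closed cone $\Sigma\subset\A'$ where the Weierstrass surface is singular above every $t_i$ has codimension $2e$. The subset of $\Sigma$ where no $t_i$ has Kodaira type $I_2$ has codimension $e$ in $\Sigma$, and $\Sigma\cap\B'$ has codimension at least $e$ in $\Sigma$. Cutting $\Sigma$ with general weighted hypersurfaces, we get a projective variety $\Lambda\subset P$ of dimension $e-1$ that avoids both subsets. We will show that all constituents of $j_!(\det V)[N]$ restrict to zero on $\Lambda$. The lemma then follows from Lemmas \ref{lefschetz} and \ref{betti}(a).

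Work in the strict henselization of $\A'$ at a point above $\Lambda$. Say $t_1$ has type $I_2$ there, and choose the coordinate $t$ such that $\infty$ is not a root of $\Delta_f$. Let $G$ be the monic factor of $\Delta_f$ that Hensel's lemma attaches to the other multiple roots. We have $\deg G<h$. Let $Z$ be the hypersurface on which the critical value of $x^3+A(t)x+B(t)$, at its nondegenerate critical point near the node above $t_1$, is zero.

Replacing $B_1$ by $B_1+\tau G$ changes this critical value with derivative $G(t_1)G_0(t_1)\ne0$. So this operation identifies $\A'$ locally with $Z\times\A^1$. It changes neither $u$ nor $G$, because $G$ still divides the new discriminant. The complement of the preimage of $U$ is therefore given by $\tau d=0$, where $d=u\cdot\mathrm{disc}(G)$ is a function on $Z$.

The quadratic character $\det V$ is ramified along $\tau=0$, by the Picard--Lefschetz formula. So it is the Kummer sheaf of $\tau d'$ for some divisor $d'$ of $d$. Locally, its extension by zero is thus the external product of a sheaf on $Z$ and the extension by zero $\mathcal L$ of the quadratic Kummer sheaf on $\Gm$. As $\mathcal L[1]$ is a simple perverse sheaf, every constituent has $\mathcal L[1]$ as a factor and vanishes on $\tau=0$.
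\end{proof}

For the first estimate we use a probabilistic model. At each place $v$ of $\F_q(t)$, choose $f \bmod v^2$ uniformly subject to $v^2\nmid\Delta_f$, and do this independently for different $v$. Formula (\ref{trace}) turns the power sums $p_j$ into random variables. Let $\E_\infty$ be the resulting linear functional on symmetric functions. Let $o_\lambda=\det(h_{\lambda_i-i+j}-h_{\lambda_i-i-j})$ be the universal orthogonal character, where the $h_a$ are the complete symmetric functions. It specializes to $\chi_\lambda$ when $\lambda$ has at most $b/2$ parts, see [KT].

\begin{lemma}\label{euler}
If $\lambda_{k+1}\le k$ and $q$ is large in terms of $k$, then $|\E_\infty o_\lambda|\le C_k(2q^{-1/7})^{|\lambda|}$.
\end{lemma}
\begin{proof}
Take variables $x_i,y_i$ for $i\le n\le k$. Put $\pi_j=\sum_i(y_i^j-x_i^j)$ and
$$\Pi=\prod_i\frac{L(x_i)}{L(y_i)}=\exp\sum_j\frac{\pi_jp_j}j,\qquad\Omega=\exp\sum_d\frac{\pi_d^2+\pi_{2d}}{2d}.$$
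By Littlewood's identity, see [KT], the linear map that sends each Schur function $s_\mu$ to $o_\mu$ sends $\Pi$ to $\Pi/\Omega$. We first show that $\E_\infty\Pi/\Omega$ is holomorphic and $O_k(1)$ for $|x_i|,|y_i|\le q^{1/7}$.

Let $v$ have degree $d$ and put $Q=q^d$. Let $\theta$ be Frobenius on $H^1$ of the fiber at $v$, divided by $Q^{1/2}$. By (\ref{trace}), the factor of $\Pi$ at $v$ is $\exp(-\sum_j\pi_{jd}Q^{-j/2}\tr\theta^j/j)$. Quadratic twisting shows that $\tr\theta$ has mean $0$. The mean of $a_t^2$ over all $(A,B)\in\F_Q^2$ is $Q-1$. So $(\tr\theta)^2$ and $\tr\theta^2$ have means $1+O(Q^{-1})$ and $-1+O(Q^{-1})$. The logarithm of the mean of the factor at $v$ is therefore
$$\frac{\pi_d^2+\pi_{2d}}{2Q}+O_k(Q^{-15/14}).$$
There are $q^d/d+O(q^{d/2})$ places of degree $d$. So the sum of these logarithms, minus $\log\Omega$, converges uniformly when grouped by degree, and is bounded as required.

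Write $\lambda=(\alpha_1,\dots,\alpha_n\mid\beta_1,\dots,\beta_n)$ in Frobenius notation, so that $n\le k$. By Giambelli's formula, $\pm s_\lambda$ is the coefficient of $\prod y_i^{\alpha_i}x_i^{\beta_i}$ in
$$\det\Big(\frac{L(x_j)/L(y_i)-1}{y_i-x_j}\Big).$$
Expand the determinant and apply the functional $s_\mu\mapsto\E_\infty o_\mu$. We obtain a holomorphic function on the polydisc that is $O_k(q^{-n/7})$ on the torus $|y_i|=2|x_i|=q^{1/7}$. Since $|\lambda|=n+\sum(\alpha_i+\beta_i)$, Cauchy's estimate proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propsmall}]
Let $\xi$ be a function on $\A_h(\F_q)$ with $|\xi|\le1$ that depends only on $f$ modulo a divisor of degree at most $h/32$. We use the squarefree sieve. Consider the sum of $\mu(D)$ over the effective divisors $D$ on $\P^1$ with $\deg D\le h/2$ such that $\Delta_f$ vanishes on $2D$. Outside $\B$ this is the indicator function of $U_h$. On $\B$ it is at most $2^{6h}$ in absolute value. Indeed, for $\Delta_f=0$ it vanishes, since $\sum\mu(D)z^{\deg D}=(1-z)(1-qz)$.

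For each such $D$, the average of $\xi$ times the divisibility condition is given exactly by the Chinese remainder theorem. The condition $v^2\mid\Delta_f$ has density at most $2q^{-2\deg v}$, so extending the resulting sum to all $D$ costs $O((2/q)^{h/2})$. With Lemma \ref{bad}(a), and taking $\xi=1$ first, we get $\#U_h(\F_q)\ge\frac12q^{10h+2}$ and
\begin{equation}\label{sieve}
\E\,\xi=\E_\infty\xi+O(C^hq^{-h/4}).
\end{equation}

The determinant defining $o_\lambda$ is a signed sum of at most $\prod_i2(\lambda_i+1)\le4^m$ products of functions $h_a$, each product of degree at most $m$. Every $h_a$ is a convex combination of products of power sums. By (\ref{trace}), $o_\lambda$ is thus a linear combination of functions $\xi$ as above, with coefficients whose absolute values add up to at most $(16q^{1/2})^m$. The first estimate now follows from (\ref{sieve}) and Lemma \ref{euler}. Summing Lemma \ref{sign} over residue classes gives $|\E(\det\cdot\xi)|\le C^hq^{-e/2}$. As $(m-e)/2\le\frac12-h/64\le-h/128$, the second estimate follows.
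\end{proof}

\section{Random orthogonal matrices}\label{random}

Let $\langle\cdot\rangle$ denote the average over $SO(b)$. Fix a smooth real function $\psi$ supported in $(-1,1)$ with $\psi(0)=1$. For $\epsilon>0$ define the mollified polynomial
$$Y_\epsilon(z)=L(z)\sum_{a\ge0}\psi\Big(\frac a{\epsilon b}\Big)\tr(\Sym^a\Theta)\,z^a.$$
Let $D_n$ be the average of $Y_\epsilon(\zeta)-1$ over the $\varphi(n)$ primitive $n$-th roots of unity $\zeta$. This is a real class function.

\begin{proposition}\label{rmt}
Fix $k$ and $\epsilon,\epsilon_1,\dots,\epsilon_k>0$. Let $z,z_1,\dots,z_k$ lie on the unit circle, and put $Y_i=Y_{\epsilon_i}(z_i)$.
\begin{itemize}
\item[{\rm(a)}] The moment $\langle Y_1\cdots Y_k\rangle$ is bounded independently of $b$ and the $z_i$.
\item[{\rm(b)}] If the $z_i$ are fixed and $z_i\ne z_j^{\pm1}$ whenever $i\le l<j$, then $\langle Y_1\cdots Y_k\rangle-\langle Y_1\cdots Y_l\rangle\langle Y_{l+1}\cdots Y_k\rangle$ tends to $0$ as $b\to\infty$.
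\item[{\rm(c)}] For fixed $z$ we have $\langle Y_\epsilon(z)\rangle\to1$ as $b\to\infty$.
\item[{\rm(d)}] For $n\ge3$ with $\varphi(n)\le b$ we have $\langle D_n^k\rangle\ll n^{-k/3}$, uniformly in $b$.
\end{itemize}
\end{proposition}
\begin{proof}
For $0<|x|\le 1$ and $|y|<1$ we have, see [CFS],
\begin{equation}\label{one}
\Big\langle\frac{L(x)}{L(y)}\Big\rangle=\frac{1-xy+x^b(1-y/x)}{1-y^2}.
\end{equation}
If $e^{\pm i\theta}$ runs over the pairs of eigenvalues, the numbers $2\cos\theta$ form an orthogonal polynomial ensemble. So the determinantal formula of Fyodorov and Strahov applies, see [BOS], Prop.~2.2 and Thm.~3.1. With $R_i=L(x_i)/L(y_i)$, $s_i=x_i+x_i^{-1}$, and $t_i=y_i+y_i^{-1}$, it reads
\begin{equation}\label{many}
\Big\langle\prod_{i\in J}R_i\Big\rangle=\det(a_{ij})_{i,j\in J}\prod_{i,j\in J,\ i<j}(1+c_{ij}),
\end{equation}
where
$$a_{ij}=\frac{s_i-t_i}{s_i-t_j}\Big\langle\frac{L(x_i)}{L(y_j)}\Big\rangle,\qquad c_{ij}=\frac{(s_i-t_i)(s_j-t_j)}{(s_i-s_j)(t_j-t_i)}.$$

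For real $u_j,u_j'$ put
$$x_j=z_j\exp\big(-(j+\sqrt{-1}\,u_j)/b\big),\qquad y_j=z_j\exp\big(-(k+j+\sqrt{-1}\,u_j')/b\big).$$
Apply Fourier inversion to $\psi(\sigma/\epsilon_j)e^{(k+j)\sigma}$, and to a smooth compactly supported function that equals $e^{j\sigma}$ on $[0,1]$. This writes $Y_j$ as the integral of $R_j$ against a Schwartz function of $(u_j,u_j')$ that has integral $1$ and does not depend on $b$ or $z_j$. We may therefore allow implied constants to grow polynomially in the $u_j$ and $u_j'$.

Put $\alpha_{ij}=b^{-1}+|z_i-z_j|$ and $\beta_{ij}=b^{-1}+|z_i-\overline z_j|$. The $2k$ variables lie on circles whose distances from each other and from the unit circle are $\gg1/b$. So for distinct variables $w\in\{x_i,y_i\}$ and $w'\in\{x_j,y_j\}$ we have
$$|w-w'|\asymp\alpha_{ij},\qquad|1-ww'|\asymp\beta_{ij},\qquad|w+w^{-1}-w'-w'^{-1}|\asymp\alpha_{ij}\beta_{ij}.$$
Set $\gamma_{ii}=1/(b\beta_{ii})$, and $\gamma_{ij}=1/(b\min(\alpha_{ij},\beta_{ij}))$ for $i\ne j$. All these numbers are at most $1$. Replacing $a_{ij}$ by $a_{ij}\beta_{jj}/\beta_{ii}$ does not change (\ref{many}). After doing so, (\ref{one}) and the inequality $\beta_{ii}\le\alpha_{ij}+\beta_{ij}$ give
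\begin{equation}\label{edges}
a_{ii}-1\ll\gamma_{ii},\qquad a_{ij}\ll\gamma_{ij},\qquad c_{ij}\ll\gamma_{ij}^2\qquad(i\ne j).
\end{equation}
This proves (a), (b), and (c) for $z\ne\pm1$. For $z=\pm1$, formula (\ref{one}) gives $\langle Y_\epsilon(z)\rangle=2\sum_a(-1)^a\psi(a/\epsilon b)$, which tends to $1$.

For (d), expand (\ref{many}) as a polynomial in the quantities on the left-hand sides of (\ref{edges}). By inclusion and exclusion over $J$, the moment $\langle\prod_i(R_i-1)\rangle$ is the sum of those terms for $J=\{1,\dots,k\}$ that involve every index. Each term is $\ll\prod\gamma_{ij}$, the product taken over the edges of a graph on $\{1,\dots,k\}$ in which every vertex lies on an edge or a loop.

The sum of $\gamma_{ij}$, or of $\gamma_{ii}$, over all $n$-th roots of unity $z_i$ is $\ll1+(n/b)\log n\ll(\log n)^2$, since $n/b\le n/\varphi(n)$. Now sum over all $z_i$. Using a spanning tree, we see that a component with $m\ge2$ vertices contributes $\ll\varphi(n)(\log n)^{2m-2}$. A component with one vertex contributes $\ll(\log n)^2$. Dividing by $\varphi(n)^k$ gives $\langle D_n^k\rangle\ll(\log n)^{2k}\varphi(n)^{-k/2}\ll n^{-k/3}$.
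\end{proof}

\section{Proof of the main theorem}\label{final}

\begin{proof}[Proof of Proposition \ref{equi}]
By the Cauchy--Schwarz inequality it suffices to show that $\sum|\E\,\chi|^2\le\epsilon^2$, where $\chi$ runs over the nontrivial irreducible $k$-admissible characters. There are at most $C_k^h$ of these, and at most $2^m$ partitions of size $m$. By Propositions \ref{proplarge} and \ref{propsmall}, the sum is at most
$$C_k\sum_{m\ge1}(8q^{-2/7})^m+C_k^h\big(q^{-\delta h}+q^{-h/64}\big).$$
This tends to $0$ as $q\to\infty$, uniformly in $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Call $f\in U_h(\F_q)$ \emph{good} if no eigenvalue of $\Theta_f$ is a root of unity. By Lemma \ref{picard} it suffices to count the good $f$. All choices below are independent of $q$ and $h$.

Choose $\epsilon>0$ such that $\binom{b+a}a^4\le2^{h/256}$ for all $a\le\epsilon b$, and use it to define the $D_n$. By Proposition \ref{rmt}(d) there is an $n_0\ge2$ such that
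$$D=\sum_{n>n_0,\ \varphi(n)\le b}D_n^4$$
satisfies $\langle D\rangle\le\frac14$ for all $b$. Let $\zeta_1,\dots,\zeta_m$ be the roots of unity of order at most $n_0$ in the closed upper half plane. Choose $\epsilon_0>0$ such that $\binom{b+a}a^{4m}\le2^{h/256}$ for all $a\le\epsilon_0b$, and put
$$W=\prod_{i=1}^m|Y_{\epsilon_0}(\zeta_i)|^2,\qquad\Phi=W\cdot(1-D).$$
Both $\Phi$ and $W^2$ are $(4m+4)$-admissible. They vanish outside $SO(b)$, where $L(1)=0$. Their $L^2$-norms are bounded, by parts (a) and (d) of Proposition \ref{rmt} and the inequalities of H\"older and Minkowski.

Suppose that $\Theta_f$ has an eigenvalue of finite order $n$. If $n\le n_0$, then $W(\Theta_f)=0$. If $n>n_0$, then $L$ vanishes at all primitive $n$-th roots of unity, so $\varphi(n)\le b$ and $D_n(\Theta_f)=-1$. Hence $\Phi(\Theta_f)\le0$ if $f$ is not good, while $\Phi\le W$ everywhere.

Let $b\to\infty$. Parts (b) and (c) of Proposition \ref{rmt} give $\langle W\rangle\ge1+o(1)$. For each $n>n_0$, part (b) shows that $\langle WD_n^4\rangle-\langle W\rangle\langle D_n^4\rangle$ tends to $0$. This difference is $O(n^{-4/3})$ uniformly in $b$, by (a) and (d). By dominated convergence we get
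$$\langle\Phi\rangle=\langle W\rangle(1-\langle D\rangle)+o(1)\ge\tfrac34+o(1).$$
So $\int_{O(b)}\Phi\ge\frac13$ for large $h$. By Proposition \ref{equi} there are absolute constants $q_0$, $h_0$, and $C$ such that $\E\,\Phi\ge\frac14$ and $\E\,W^2\le C$ for all $q\ge q_0$ and $h\ge h_0$. If $\kappa$ is the proportion of good elements in $U_h(\F_q)$, then
$$\tfrac14\le\E(W\cdot1_{\rm good})\le(C\kappa)^{1/2}.$$
With the lower bound for $\#U_h(\F_q)$ in Proposition \ref{propsmall}, this proves the theorem for $h\ge h_0$.

Finally, fix $h$ with $2\le h<h_0$. As $q\to\infty$ we have $\#U_h(\F_q)\sim q^{10h+2}$, and the $\Theta_f$ become equidistributed in $O(b)$ by [De]. By Lemma \ref{betti}(a) this is uniform in the characteristic. The matrices that have no eigenvalue of finite order $n$ with $\varphi(n)\le b$ form an open set of measure $\frac12$. So after enlarging $q_0$ and decreasing $c$, the theorem also holds for these finitely many $h$.
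\end{proof}

\section*{References}
{\small
\begin{itemize}\setlength\itemsep{0pt}
\item[{[AS]}] Adolphson, A. and Sperber, S., On the degree of the $L$-function associated with an exponential sum, {\em Compositio Math.} {\bf 68} (1988).
\item[{[Am]}] Ambrosi, E., Specialization of N\'eron--Severi groups in positive characteristic, arXiv:1810.06481.
\item[{[An]}] Andr\'e, Y., Pour une th\'eorie inconditionnelle des motifs, {\em Publ. Math. IH\'ES} {\bf 83} (1996).
\item[{[Ba]}] Bal\c{c}{\i}k, I., Average rank of elliptic curves over function fields, arXiv:2510.25630.
\item[{[Be]}] Beilinson, A., On the derived category of perverse sheaves, {\em Lecture Notes in Math.} {\bf 1289} (1987).
\item[{[BBD]}] Beilinson, A., Bernstein, J., and Deligne, P., Faisceaux pervers, {\em Ast\'erisque} {\bf 100} (1982).
\item[{[BDPW]}] Bergstr\"om, J., Diaconu, A., Petersen, D., and Westerland, C., Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$-functions, arXiv:2302.07664.
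\item[{[BS]}] Bhargava, M. and Shankar, A., Ternary cubic forms having bounded invariants, and the existence of a positive proportion of elliptic curves having rank 0, {\em Ann. of Math.} {\bf 181} (2015).
\item[{[BSW]}] Bhargava, M., Shankar, A., and Wang, X., Geometry-of-numbers methods over global fields II: Coregular representations, arXiv:2604.16978.
\item[{[BOS]}] Borodin, A., Olshanski, G., and Strahov, E., Giambelli compatible point processes, {\em Adv. in Appl. Math.} {\bf 37} (2006).
\item[{[Br]}] Brumer, A., The average rank of elliptic curves I, {\em Invent. Math.} {\bf 109} (1992).
\item[{[CFS]}] Conrey, J.B., Forrester, P., and Snaith, N., Averages of ratios of characteristic polynomials for the compact classical groups, {\em Int. Math. Res. Not.} (2005).
\item[{[Co]}] Cox, D., The Noether--Lefschetz locus of regular elliptic surfaces with section and $p_g\ge2$, {\em Amer. J. Math.} {\bf 112} (1990).
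\item[{[De]}] Deligne, P., La conjecture de Weil II, {\em Publ. Math. IH\'ES} {\bf 52} (1980).
\item[{[FLR]}] Feng, T., Landesman, A., and Rains, E., The geometric distribution of Selmer groups of elliptic curves over function fields, arXiv:2003.07517.
\item[{[Il1]}] Illusie, L., Autour du th\'eor\`eme de monodromie locale, {\em Ast\'erisque} {\bf 223} (1994).
\item[{[Il2]}] Illusie, L., Perversit\'e et variation, {\em Manuscripta Math.} {\bf 112} (2003).
\item[{[dJ]}] de Jong, A.J., Counting elliptic surfaces over finite fields, {\em Mosc. Math. J.} {\bf 2} (2002).
\item[{[dJF]}] de Jong, A.J. and Friedman, R., On the geometry of principal homogeneous spaces, {\em Amer. J. Math.} {\bf 133} (2011).
\item[{[Ka1]}] Katz, N., Sums of Betti numbers in arbitrary characteristic, {\em Finite Fields Appl.} {\bf 7} (2001).
\item[{[Ka2]}] Katz, N., {\em Moments, Monodromy, and Perversity}, Ann. of Math. Studies {\bf 159}, 2005.
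\item[{[KT]}] Koike, K. and Terada, I., Young-diagrammatic methods for the representation theory of the classical groups of type $B_n$, $C_n$, $D_n$, {\em J. Algebra} {\bf 107} (1987).
\item[{[La]}] Landesman, A., The geometric average size of Selmer groups over function fields, {\em Algebra Number Theory} {\bf 15} (2021).
\item[{[MPPR]}] Miller, J., Patzt, P., Petersen, D., and Randal-Williams, O., Uniform twisted homological stability, arXiv:2402.00354.
\item[{[Ro]}] Rohrlich, D., On $L$-functions of elliptic curves and cyclotomic towers, {\em Invent. Math.} {\bf 75} (1984).
\item[{[Sa]}] Sawin, W., A representation theory approach to integral moments of $L$-functions over function fields, {\em Algebra Number Theory} {\bf 14} (2020).
\item[{[SaS]}] Sawin, W. and Shusterman, M., M\"obius cancellation on polynomial sequences and the quadratic Bateman--Horn conjecture over function fields, {\em Invent. Math.} {\bf 229} (2022).
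\item[{[SS]}] Sch\"utt, M. and Shioda, T., Elliptic surfaces, arXiv:0907.0298.
\item[{[Ul]}] Ulmer, D., Elliptic curves over function fields, {\em IAS/Park City Math. Ser.} {\bf 18} (2011).
\item[{[VL]}] Van Luijk, R., Quartic K3 surfaces without nontrivial automorphisms, {\em Math. Res. Lett.} {\bf 13} (2006).
\item[{[WZ]}] Wan, D. and Zhang, D., Betti number bounds for varieties and exponential sums, preprint, 2025.
\end{itemize}}

\end{document}
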